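\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\FF}{\mathbb F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\HI}{\mathbf{HI}}

\title{$\A^1$-homotopy type of open surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$\A^1$-homotopy theory, affine surfaces, $\A^1$-fibrations, motivic spheres}
\subjclass[2020]{14F42, 14R25}

\begin{document}
\begin{abstract}
We classify, up to $\A^1$-weak equivalence, all smooth complex affine surfaces together with their open subvarieties, and all $\A^1$-connected smooth complex surfaces. A non-proper $\A^1$-connected surface turns out to be a wedge of copies of $\PP^1$ and $\A^2\setminus\{0\}$. Consequently two $\A^1$-connected smooth surfaces are $\A^1$-weakly equivalent exactly when their spaces of complex points are homotopy equivalent.
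\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We work over $\C$. Surfaces are smooth, separated and connected. A variety $X$ is \textbf{$\A^1$-uniruled} if some cylinder $\A^1\times V$ of the same dimension dominates it.

Spaces are objects of the Morel--Voevodsky homotopy theory \cite{mv}, and $\simeq$ denotes $\A^1$-weak equivalence. Pushouts of spaces are homotopy pushouts, and $\Sigma$ is the simplicial suspension. A space is \textbf{$\A^1$-connected} if its sheaf $\pi_0^{\A^1}$ is a point. The two spheres that matter for surfaces are
$$S^{2,1}=\Sigma\Gm\simeq\PP^1,\qquad S^{3,2}=\Sigma\Gm^{\wedge2}\simeq\A^2\setminus\{0\}.$$

Asok and Morel classified the proper $\A^1$-connected surfaces up to $\A^1$-weak equivalence \cite[Theorem 3.2.1]{am}. For open surfaces, Choudhury and Roy proved that $\A^2$ is the only $\A^1$-contractible affine surface \cite{cr1}. They also proved that $\A^2\setminus\{0\}$ is the only open subvariety of an affine surface with the type of $S^{3,2}$ \cite{cr2}. Choudhury, Mandal and Roy then determined the types of the $\A^1$-fibred affine surfaces whose fibres are all reduced \cite{cmr}.

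Our first result, Theorem \ref{affine}, classifies all open subvarieties $X$ of affine surfaces, with no restriction on the fibres. There are three cases.
\begin{enumerate}
\item If $X$ is not $\A^1$-uniruled, its $\A^1$-homotopy type determines it up to isomorphism.
\item If $X$ is $\A^1$-fibred over an orbifold of non-positive Euler characteristic, the type remembers exactly the base curve and the components of the fibres with their multiplicities.
\item Otherwise the type remembers exactly the fundamental group and the Betti numbers of $X(\C)$, and we give a normal form for it.
\end{enumerate}
The third case rests on an explicit homotopy which runs the Euclidean algorithm on the multiplicities of a fibre.

Our second result, Theorem \ref{connected}, removes properness from the theorem of Asok and Morel. Every non-proper $\A^1$-connected surface $X$ satisfies
$$X\simeq(\PP^1)^{\vee b_2(X)}\vee(\A^2\setminus\{0\})^{\vee b_3(X)}.$$
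Here $X$ may contain complete curves and need not be $\A^1$-fibred. In particular a surface is a motivic $S^{2,1}$ or $S^{3,2}$ as soon as it is $\A^1$-connected and has the right Betti numbers.

The recognition of $S^{5,3}$ in \cite{cr2} uses the Whitehead theorem for $\A^1$-simply connected spaces \cite{sh}, and there is a version for nilpotent spaces \cite{abh}. Neither applies to the wedges above. Section \ref{groups} supplies what we need about their fundamental groups.

The two theorems leave out the $\A^1$-uniruled surfaces that are neither $\A^1$-connected nor open in a smooth affine surface. We do not classify those.

We freely use two standard facts. The map $X\to\pi_0^{\A^1}(X)$ is an epimorphism \cite{mv}. Also, $\A^1$-localisation commutes with base change along maps of $\A^1$-local spaces, so that colimits of spaces are universal \cite[Proposition 3.15]{ho}.

\section{$\A^1$-homotopy type of open subvarieties of affine surfaces}
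In this section we treat the three cases above in turn and prove Theorem \ref{affine}.

\begin{proposition}\label{rigid}
Let $X,Y$ be smooth irreducible varieties of the same dimension, with $X$ not $\A^1$-uniruled. If $X\simeq Y$, then $X\cong Y$.
\end{proposition}
\begin{proof}
For $U$ smooth and irreducible, let $\mathcal D(U)$ be the set of morphisms $U\to X$ with all the non-dominant ones identified to one point. This defines a Nisnevich sheaf with a map $X\to\mathcal D$. A dominant morphism $U\times\A^1\to X$ factors through $U$, since otherwise cutting down $U$ would show that $X$ is $\A^1$-uniruled. So $\mathcal D$ is $\A^1$-invariant, and the equivalence gives an element $\phi\in\mathcal D(Y)$.

There are a Nisnevich covering $p_i:X_i\to X$ and morphisms $g_i:X_i\to Y$ representing the inverse equivalence in $\pi_0^{\A^1}(Y)$. Then $g_i^*\phi=p_i$ in $\mathcal D(X_i)$. Hence $\phi$ is a dominant morphism $Y\to X$ and $\phi g_i=p_i$. Some $p_i$ has a rational section, so $\phi$ has one and is birational. Finally each $\phi^{-1}p_i=g_i$ is regular, so $\phi^{-1}$ is regular.
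\end{proof}

\subsection{Orbit curves}
Let $X$ be open in a smooth affine surface. Deleting a curve from such a surface leaves it affine. So $X$ is the complement of a finite set in a smooth affine surface $\widetilde X$.

Suppose that $X$ is $\A^1$-uniruled. Then $\widetilde X$ has negative logarithmic Kodaira dimension. It therefore has an $\A^1$-fibration $\widetilde X\to B$, whose reduced fibres are disjoint unions of affine lines \cite[Chapter 3]{mi}. We take the curve $B$ to be projective and allow empty fibres. By a theorem of Dubouloz \cite[Theorem 9]{du}, the fibration factors through an \'etale locally trivial $\A^1$-bundle $\widetilde X\to C$ over a smooth algebraic space. Over any smooth scheme mapping to $C$ this bundle is a torsor under a line bundle, so $\widetilde X\simeq C$ (see also \cite{cmr}).

The closed points $e$ of $C$ correspond to the components of the fibres, and $m(e)$ denotes the multiplicity. Concretely, $C$ agrees with $B$ over a dense open set $B^\circ$. Each of the finitely many other points $e$, lying over $b\in B$, is attached by a \emph{chart}. This is a pointed smooth curve $(N,n)\to(B,b)$, with ramification index $m(e)$ at $n$, glued to $B^\circ$ along an \'etale map $N^\times=N\setminus\{n\}\to B^\circ$. Then $N\to C$ is a Nisnevich neighbourhood of $e$.

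We call any space built in this way an \emph{orbit curve}. It is determined by $B$ and the lists of multiplicities. Let $U\to B$ be a non-constant morphism from a smooth variety. Nisnevich locally along the preimage of $b$, a lift of it to $C$ consists of a point $e$ over $b$ and an $m(e)$-th root of the pull-back of a local parameter at $b$.

Following Campana \cite{ca}, let $m_b$ be the least multiplicity over $b$, with $m_b=\infty$ for an empty fibre. Put
$$\chi(C)=2-2g(B)-\sum_{b\in B}\Big(1-\frac1{m_b}\Big).$$

Let $F_e$ be the fibre of $X\to C$ over $e$. It is a non-empty open subset of $\A^1$. Let $S$ be the finite set of $e$ with $F_e\ne\A^1$. For a pointed curve $N$ write
$$N(F)=N^\times\cup_{N^\times\times F}(N\times F).$$
Choose small Nisnevich neighbourhoods $N_e$ of the points $e\in S$ over which $\widetilde X$ is trivial. Then $N_e\times F_e\to X$ is a Nisnevich neighbourhood of $F_e$. Since $X$ is an $\A^1$-bundle over $C\setminus S$, we obtain
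\begin{equation}\label{glue}
X\simeq(C\setminus S)\cup_{\coprod N_e^\times}\coprod_{e\in S}N_e(F_e)\simeq C\cup_{\coprod N_e}\coprod_{e\in S}N_e(F_e),
\end{equation}
where $N_e\to N_e(F_e)$ is given by any point of $F_e$.

\begin{lemma}\label{nonpos}
Let $C$ be an orbit curve.
\begin{enumerate}
\item Let $U,V$ be smooth and connected. A morphism $h:U\times V\to C$ factors through $U$ if its composite with $C\to B$ does.
\item If $\chi(C)\le0$, then $C$ is an $\A^1$-invariant sheaf.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $U\to B$ is constant, so is $h$. Otherwise fix $v\in V$ and compare $h$ with $h(-,v)$. They agree over $B^\circ$. Let $u\in U$ lie over a point outside $B^\circ$. Both maps send the connected set $\{u\}\times V$ to the same point $e$. Their roots of the local parameter differ by a root of unity, which is locally constant along $\{u\}\times V$ and equals $1$ at $(u,v)$. So the maps agree.

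(2) By (1) it suffices to show that every $\A^1\to C$ is constant in $B$. If not, it gives a morphism $\PP^1\to B$ of degree $\delta>0$, and $B=\PP^1$. At most $\delta/m_b$ points of $\A^1$ lie over $b$. The Riemann--Hurwitz formula gives $2\delta-2\ge\delta\sum_b(1-1/m_b)-1$, so $\chi(C)>0$.
\end{proof}

\begin{proposition}\label{middle}
Let $X\to C$ and $X'\to C'$ be as above, with $\chi(C),\chi(C')\le0$. Then $X\simeq X'$ if and only if there is an isomorphism $C\cong C'$ under which corresponding fibres are isomorphic.
\end{proposition}
\begin{proof}
Sufficiency follows from \eqref{glue}.

For necessity, let $C''$ be any orbit curve with $\chi(C'')\le0$. By Lemma \ref{nonpos}(2), a morphism $X\to C''$ descends to $C\setminus S$. By Lemma \ref{nonpos}(1), its restriction to $N_e\times F_e$ then descends to $N_e$. So it factors uniquely through $C$. These targets are $\A^1$-local. Hence an equivalence $X\simeq X'$ lies over an isomorphism $C\cong C'$.

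Base change to a point $e$ gives $F_e\simeq F'_e$. The line is contractible and its other non-empty open subsets are $\A^1$-invariant sheaves, so $F_e\cong F'_e$.
\end{proof}

\subsection{The Euclidean algorithm}
Let $M_m$ be the orbit curve over $\A^1$ obtained by attaching to $\Gm$ one origin of multiplicity $m$. It is the cone of the $m$-th power map of $\Gm$, and $M_1=\A^1$.

\begin{lemma}\label{slide}
For every $n\in\Z$, the maps $\Gm\to M_m$ given by $z^n$ and $z^{n-m}$ are $\A^1$-homotopic.
\end{lemma}
\begin{proof}
On $\Gm\times\A^1$ put
$$q=(1-s)^m+s^mz,\qquad h=z^{n-m}q^m.$$
On the curve $\{q=0\}$ we have $s\ne0,1$, and $z=-((1-s)/s)^m$ is the $m$-th power of a unit. So $z$, and hence $h$, has an $m$-th root on a Nisnevich neighbourhood of this curve. Thus $h$ lifts to $M_m$. It equals $z^{n-m}$ at $s=0$ and $z^n$ at $s=1$.
\end{proof}

Assume that $\chi(C)>0$. Then $B=\PP^1$. Either $m_b>1$ for at most two points $b$, not both with empty fibre, or there are three such points and their multiplicities form a Platonic triple:
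$$(2,2,n)\ (n\ge2),\qquad(2,3,3),\qquad(2,3,4),\qquad(2,3,5).$$
Let $C_0\subset C$ be an open subspace that keeps exactly one point $e_b$, of multiplicity $m_b$, from each non-empty fibre.

\begin{lemma}\label{lines}
If $m=m_b$ is finite, there is a morphism $j:M_m\to C_0$ which sends the origin to $e_b$ and is \'etale there.
\end{lemma}
\begin{proof}
We need a morphism $\lambda:\A^1\to B$ with $\lambda(0)=b$, unramified at $0$, such that for each $x\ne0$ the number $m_{\lambda(x)}$ is finite and divides the ramification index at $x$.

\textbf{Case 1:} There are at most two points with $m_{b'}>1$. Choose a coordinate on $B$ such that they lie in $\{0,\infty\}$, $m_0$ is finite and $b\ne\infty$. Take $\lambda=x$ if $b=0$, and $\lambda=b(1+x)^{m_0}$ otherwise.

\textbf{Case 2:} There are three. The corresponding finite subgroup of $\mathrm{PGL}_2$ gives a Galois covering $\pi:\PP^1\to B$ with ramification indices $m_{b'}$. Choose a coordinate $w$ such that $\pi(0)=b$ and the stabiliser of $0$ acts by $m$-th roots of unity. Define $\lambda$ by $\lambda(w^m)=\pi(w)$.
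\end{proof}

If $e\in C$ lies over $b$ and $n=m(e)$, then $z\mapsto j(z^n)$ extends from $\Gm$ to a morphism
$$\rho_e:\A^1\to C,\qquad\rho_e(0)=e,$$
which is \'etale at $0$. The images of the $\rho_e$ are cofinite, so any two points of $C$ are joined by a chain of lines. Wedges with $C$ therefore do not depend on a base point.

For a Platonic triple, let $M_{p,q,r}$ be the orbit curve with exactly one point over each point of $\PP^1$, of multiplicities $p,q,r$ over $0,1,\infty$ and $1$ elsewhere.

\begin{proposition}\label{normal}
If $\chi(C)>0$, then
$$X\simeq M\vee(\PP^1)^{\vee a}\vee(\A^2\setminus\{0\})^{\vee c},$$
where $M$ is some $M_d$ or $M_{p,q,r}$, $a\ge0$, and $c$ is the number of points of $\widetilde X\setminus X$.
\end{proposition}
\begin{proof}
\textbf{Step 1:} In \eqref{glue}, take $N_e$ to be a Zariski neighbourhood of $0$ in $\A^1$, mapped to $C$ by $\rho_e$. Since $\A^1\cup_{N_e}N_e(F_e)=\A^1(F_e)$, we get $X\simeq C\vee\bigvee_e\A^1(F_e)$. If $F$ is the complement of $l$ points in $\A^1$, homotopy purity gives $\Sigma F\simeq\A^1/F\simeq(\PP^1)^{\vee l}$. The space $\A^1(F)$ is the join of $\Gm$ and $F$, so
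\begin{equation}\label{join}
\A^1(F)\simeq\Gm\wedge\Sigma F\simeq(\A^2\setminus\{0\})^{\vee l}.
\end{equation}
It remains to treat $C$.

\textbf{Step 2:} Suppose that $e\ne e_b$ lies over $b$. Put $n=m(e)$ and $m=m_b\le n$. Here $\rho_e^{-1}(e)=\{0\}$, so Nisnevich excision shows that $C$ is the cone of
$$\Gm\to C\setminus\{e\},\qquad z\mapsto j(z^n).$$
By Lemma \ref{slide} we may replace $n$ by $n-m$. If $n=m$, the new map is constant and $C\simeq(C\setminus\{e\})\vee\PP^1$. If $n>m$, the same excision identifies the new cone with the orbit curve in which $e$ has multiplicity $n-m$.

In both cases no $m_b$ increases, so $\chi$ stays positive, and the sum of the multiplicities over $b$ drops. After finitely many steps every fibre has at most one point.

\textbf{Step 3:} The resulting curve is $M_d$, or $M_{p,q,r}$, or $M_p$ with a point of some multiplicity $q\ge1$ attached at infinity. The last is the cone of $z^{-q}:\Gm\to M_p$. By Lemma \ref{slide} it is equivalent to the cone of $z^n$ with $n>0$ and $n\equiv-q\bmod p$. This is the orbit curve with multiplicities $p,n$ over $0$ and empty fibre over $\infty$. Step 2 turns it into $M_{\gcd(p,n)}\vee\PP^1$.
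\end{proof}

\begin{theorem}\label{affine}
Let $X$ be a non-empty open subvariety of a smooth complex affine surface. Exactly one of the following holds, and which one holds depends only on the $\A^1$-homotopy type of $X$:
\begin{enumerate}
\item $X$ is not $\A^1$-uniruled;
\item $X$ has an orbit curve with $\chi\le0$;
\item $X$ has an orbit curve with $\chi>0$.
\end{enumerate}
Two such surfaces $X,X'$ in the same class are $\A^1$-weakly equivalent if and only if, respectively:
\begin{enumerate}
\item $X\cong X'$;
\item there is an isomorphism $B\cong B'$ such that corresponding fibres of $X\to B$ and $X'\to B'$ have the same components, up to isomorphism, with the same multiplicities;
\item $X(\C)$ and $X'(\C)$ have isomorphic fundamental groups and the same Betti numbers.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition \ref{rigid} settles the first class and separates it from the others. In the third class $\pi_0^{\A^1}(X)(\C)$ is a point, by Proposition \ref{normal}. In the second it surjects onto $C(\C)$, by Lemma \ref{nonpos}. This separates these two classes. Proposition \ref{middle} settles the second.

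For the third, apply complex realisation to Proposition \ref{normal}. The realisation of $M_d$ is a circle with a disc attached by degree $d$. It has $\pi_1=\Z/d$ and $b_2=0$. The realisation of $M_{p,q,r}$ is a pair of pants with discs attached by degrees $p,q,r$. It has $b_2=1$, and its fundamental group is dihedral of order $2n$, $A_4$, $S_4$ or $A_5$. All these groups are pairwise non-isomorphic. So $\pi_1$ determines $M$, and then $b_2$ and $b_3$ determine $a$ and $c$. Conversely, realisation shows that these data are invariants of the $\A^1$-homotopy type.
\end{proof}

\begin{example}
Let $X$ be affine and $\A^1$-fibred onto $\A^1$, with $l$ degenerate fibres, each of the form $2F+3F'$. If $l=1$, then $X\simeq\PP^1$. If $l\ge2$, then $\chi\le0$. In that case $X(\C)$ is still simply connected with $b_2=l$, but the $\A^1$-homotopy type remembers the $l$ points of $\A^1$ up to affine transformation.
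\end{example}

\section{$\A^1$-fundamental groups of wedges of spheres}\label{groups}
In this section we prove a criterion for a space to be a wedge of copies of $\PP^1$ and $\A^2\setminus\{0\}$ (Proposition \ref{recognition}). The argument is modelled on the Magnus expansion and on Stallings' theorem on central series \cite{st}. The usual infinite expansions will terminate because symbols are nilpotent.

We say \emph{strongly} and \emph{strictly invariant} for strongly and strictly $\A^1$-invariant. Let $\HI$ be the abelian tensor category of strictly invariant sheaves. Its objects are unramified. Write $\Z[G]$ for the free object of $\HI$ on a sheaf $G$, and $G_{-j}$ for the sheaf of pointed maps $\Gm^{\wedge j}\to G$. Put $K_j=\mathbf K_j^{MW}$. We use the following results of Morel \cite{mo}, together with his Hurewicz theorem.
\begin{enumerate}
\item[(M1)] The sheaf $\pi_1^{\A^1}$ is strongly invariant, and abelian strongly invariant sheaves are strictly invariant.
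\item[(M2)] For $j\ge1$, $K_j$ is the free object of $\HI$ on the pointed sheaf $\Gm^{\wedge j}$, and $(K_i)_{-j}=K_{i-j}$. Moreover $\pi_1^{\A^1}(\A^2\setminus\{0\})=K_2$, and $\pi_1^{\A^1}(\PP^1)$ is an extension of $\Gm$ by $K_2$.
\item[(M3)] The space of pointed maps from $\Gm$ to a connected $\A^1$-local space is connected, with homotopy sheaves $(\pi_n)_{-1}$.
\end{enumerate}
So for $i,j\ge1$ the sheaf $K_j$ is compact and projective in $\HI$, $K_i\otimes K_j=K_{i+j}$, and $\mathrm{Hom}(K_j,K_i)=K^{MW}_{i-j}(\C)$. The last group equals $K^M_{i-j}(\C)$ for $i\ge j$.

For a field $F\supset\C$, the ring $K_*^{MW}(F)$ is graded commutative, $[t]^2=[t][-1]$, and $[-1]^2=0$. Hence its elements of positive degree are nilpotent. It follows that:
\begin{enumerate}
\item[(N)] A subring of $K^{MW}_*(F)$ generated by finitely many homogeneous elements vanishes in all large degrees.
\end{enumerate}

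Finally, if a fibre sequence of Nisnevich sheaves of spaces has a connected $\A^1$-local base and an $\A^1$-local fibre, then its total space is $\A^1$-local. Indeed, a map from $U\times\A^1$ to the base comes from $U$, and is trivial locally on $U$.

\subsection{Generators}
The first lemma collects known facts. The argument for (2) follows Choudhury \cite{ch}; see also \cite{chh}.

\begin{lemma}\label{basic}
Let $G$ be strongly invariant.
\begin{enumerate}
\item If $G$ acts on an $\A^1$-invariant sheaf of sets $S$, the homotopy quotient is $\A^1$-local, and stabilisers of points of $S(\C)$ are strongly invariant.
\item If $H\to G$ is a homomorphism with $H$ strongly invariant, its kernel and its image $\bar H$ are strongly invariant, and $G/\bar H$ is $\A^1$-invariant.
\item The centre $Z(G)$ and the quotient $G/Z(G)$ are strongly invariant.
\item $G_{-j}$ is strongly invariant. It is nilpotent of class at most $2$ for $j=1$, and abelian for $j\ge2$.
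\end{enumerate}
\end{lemma}
\begin{proof}
(1) The quotient fibres over $BG$ with fibre $S$, and the stabilisers are its fundamental groups.

(2) The kernel is a stabiliser. We have $G/\bar H=\pi_0\Phi$, where $\Phi$ is the fibre of $BH\to BG$ and is $\A^1$-local. Suppose that $g\in G(U)$ lies in $\bar H$ generically. Then $g:U\to\Phi$ factors through $U/U'$ for a dense open $U'$. This quotient is $\A^1$-connected \cite[Lemma 6.1.4]{mo2}, so $g\in\bar H(U)$.

Thus sections of $G/\bar H$ are determined generically, and $\A^1$-invariance can be tested on lines $\A^1_F$ over function fields. Such a line has Nisnevich homotopy dimension one. So a section of $\pi_0\Phi$ over it lifts to $\Phi$ and is constant. Now $\bar H$ is a stabiliser for the action on $G/\bar H$.

(3) The centre is $\pi_1$ of the internal mapping space from $BG$ to $BG$, based at the identity. For the quotient use the fibre sequence $BG\to B(G/Z(G))\to B^2Z(G)$.

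(4) The sheaves $G_{-j}$ and $G^U=G(U\times-)$ are fundamental groups of mapping spaces into $BG$, so they are strongly invariant. By (M2), a pointed map $x:\Gm^{\wedge2}\to G^U$ extends to a homomorphism on $K_2$. Hence $x(t,t)=x(t,-1)$ and $x(-1,-1)=1$.

A triple commutator in $G_{-1}$ has the form $x(t,t,t)$, with $x$ pointed in each variable. Applying the two identities to pairs of variables gives $x(t,t,t)=x(t,-1,-1)=1$. For $j\ge2$, a commutator in $G_{-j}$ has the form $x(t_1,t_1,t_2,t_2,\dots)=x(t_1,-1,t_2,-1,\dots)=1$.
\end{proof}

Let $\cW=\bigvee_i\Sigma\Gm^{\wedge j_i}$ be a finite wedge with all $j_i\in\{1,2\}$. Then $\FF=\pi_1^{\A^1}(\cW)$ is the free strongly invariant group on pointed maps $a_i:\Gm^{\wedge j_i}\to\FF$. We call a strongly invariant group $G$ \emph{finitely generated} if it is a sheaf quotient of such an $\FF$. We call the induced maps $a_i$ to $G$ its \emph{generators}.

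\begin{lemma}\label{gen}
Let $G$ be finitely generated.
\begin{enumerate}
\item If $G$ acts on an $\A^1$-invariant sheaf $S$, a section $s\in S(U)$ fixed by the generators is fixed by $G$.
\item Let $\Gamma$ be an $\A^1$-invariant quotient group of $G$ in which all $a_i(s)$ and $a_l(t)$ commute. Then $\Gamma$ is abelian and strictly invariant.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) View $s$ as a $\C$-point of $S^U$. Its stabiliser is strongly invariant, so $\FF\to G$ factors through it.

(2) Apply (1) to the conjugation action on $\Gamma$. It shows first that the generators are central, and then that every section is central.

Next let $M\to\Gamma$ be a homomorphism with $M\in\HI$. By Lemma \ref{basic}(1), its kernel is strictly invariant, hence so is its image, and its cokernel is $\A^1$-invariant. By (M2), finitely many such quotients with $M=K_2$ or $\Gm$ kill all the generators. The resulting group is trivial by (1). So $\Gamma$ is an iterated extension of strictly invariant sheaves.
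\end{proof}

\subsection{The group ring}
Let $G$ be finitely generated, and let $I$ be the augmentation ideal of $A=\Z[G]$. Put $P=\bigoplus_iK_{j_i}$. The maps $a_i-1$ define $\theta:P\to I$, which extends to the tensor algebra $T(P)=\Z\oplus T^+(P)$. Call a sheaf of groups \emph{perfect} if it has no non-zero homomorphism to an object of $\HI$.

Passing to a strongly invariant group can create sections that are not words in the generators, so the next statement is not formal.

\begin{proposition}\label{ring}
The map $T(P)\to A$ is an epimorphism. If $G=\FF$, it is an isomorphism, and every perfect subgroup of $\FF$ maps to $1$ in $A$.
\end{proposition}
\begin{proof}
Let $I'\subset I$ be the image of $T^+(P)$. Its sections are nilpotent by (N), so $1+I'$ is a subgroup of $A^\times$. We show that $S=A^\times/(1+I')$ is $\A^1$-invariant. Lemma \ref{gen}(1) then shows that $G$ maps into $1+I'$, whence $I'=I$.

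\textbf{Step 1:} Since $A/I'$ is unramified, sections of $S$ are determined generically. So it suffices to consider a section over $\A^1_F$, with $F$ a function field. It is represented by some $g\in A^\times(V)$, where $V=\A^1_F\setminus Z$ and $Z$ is finite. For $z\in Z$ let $\mathcal O_z$ be the henselian local ring and $F_z$ its fraction field. Then
$$g=g_z(1+\nu_z),\qquad g_z\in A^\times(\mathcal O_z),\quad\nu_z\in I'(F_z).$$
For $M\in\HI$ there is an exact sequence
$$0\to M(F)\to M(V)\to\bigoplus_{z\in Z}M(F_z)/M(\mathcal O_z)\to0.$$
Fix $v\in V(F)$, and let $s$ be the natural splitting whose values vanish at $v$. Define $\Theta:A(V)\to A(V)$ by $\Theta(y)=s\big((\nu_zy)_z\big)$.

Suppose that $\Theta^n(1)=0$ for large $n$. Then $u=\sum_{n\ge0}(-\Theta)^n(1)$ lies in $1+I'(V)$ and satisfies $u+\Theta(u)=1$. So $(1+\nu_z)u$ is regular at each $z$. Hence $gu\in A^\times(\A^1_F)=A^\times(F)$, and the section is constant.

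\textbf{Step 2:} We prove that $\Theta^n(1)=0$ for large $n$. Write $\nu_z=\sum_l\tau_l(\sigma_{z,l})$, with finitely many maps $\tau_l:K_{n_l}\to I'$, where $n_l\ge1$ and $\sigma_{z,l}\in K_{n_l}(F_z)$. Define operators on $K_*(V)$ by $\Theta_l(y)=s\big((\sigma_{z,l}y)_z\big)$. Naturality of $s$ gives
$$\Theta^n(1)=\sum_{l_1,\dots,l_n}(\tau_{l_1}\cdots\tau_{l_n})\big(\Theta_{l_1}\cdots\Theta_{l_n}(1)\big).$$

Let $F'/F$ be a finite extension splitting $Z$. By \cite[Theorem 3.24]{mo}, $K_*(V_{F'})$ is a free right $K_*(F')$-module on $1$ and the symbols $[t-z]$. The $\Theta_l$ commute with base change and are right linear. Applying (N) to their matrix entries shows that all $\Theta_{l_1}\cdots\Theta_{l_n}(1)$ vanish over $F'$ for large $n$.

These elements have degree at least $n$, so it remains to see that $K_d(E)\to K_d(F'(t))$ is injective for $E=F(t)$ and large $d$. The field $E$ has finite transcendence degree over $\C$. So high powers of the fundamental ideal of $W(E)$ vanish, and $K_d(E)=K^M_d(E)$ for large $d$. The $p$-torsion of this group is a quotient of $H^{d-1}(E,\Z/p(d))$. By \cite{vo2} this is an \'etale cohomology group, and it vanishes for $d-1>\operatorname{trdeg}_\C E$. Thus $K_d(E)$ is torsion-free, and the norm gives the injectivity.

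\textbf{Step 3:} Let $G=\FF$. The group $\Gamma_n=1+T^+(P)/T^{>n}(P)$ is an iterated central extension of objects of $\HI$, so it is strongly invariant. Sending $a_i$ to $1$ plus the universal symbol in $K_{j_i}$ defines $\FF\to\Gamma_n$. So every truncation map of $T(P)$ factors through $A$, and $T(P)\to A$ is injective. A perfect subgroup has trivial image in each $\Gamma_n$, by induction on $n$, and hence in $A^\times$.
\end{proof}

\begin{lemma}\label{nakayama}
Let $P'$ be a finite sum of sheaves $K_j$ with $j\ge1$, and let $M\in\HI$ be a quotient of the $A$-module $A\otimes P'$. If $M=IM$, then $M=0$.
\end{lemma}
\begin{proof}
By Proposition \ref{ring}, $T^+(P)\otimes P'\to M$ is an epimorphism. So $P'\to M$ lifts to $\phi:P'\to T^+(P)\otimes P'$. It then factors through each iterate $P'\to T^+(P)^{\otimes n}\otimes P'$. The matrix entries of the iterates lie in the subring of $K_*^{MW}(\C)$ generated by the finitely many entries of $\phi$. Their degrees tend to infinity with $n$, so they vanish for large $n$ by (N).
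\end{proof}

Write $G^{ab}=I/I^2$. This is the universal object of $\HI$ receiving a homomorphism from $G$. By Lemma \ref{basic}(2), $G\to G^{ab}$ is an epimorphism.

\begin{proposition}\label{onto}
Let $H\to G$ be a homomorphism of finitely generated groups. If $H^{ab}\to G^{ab}$ is an epimorphism, so is $H\to G$.
\end{proposition}
\begin{proof}
\textbf{Step 1:} The map $\Z[H]\to A=\Z[G]$ is an epimorphism. Let $A'$ be its image. By hypothesis, projectivity and Proposition \ref{ring}, we can write $\theta=\beta+\theta\circ\phi$, with $\beta:P\to A'$ and $\phi:P\to T^{\ge2}(P)$. Substitute this identity for every occurrence of $\theta$ on its right side, and repeat. After $n$ substitutions, each word that still contains $\theta$ has length greater than $n$. Its coefficient lies in the subring generated by the entries of $\phi$, and has degree at least the length minus $2$. By (N) these coefficients vanish for large $n$. So $\theta$ lands in $A'$, and $A'=A$.

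Let $\bar H$ be the image of $H$. We have shown:
\begin{enumerate}
\item[($*$)] A map of sheaves of sets from $G$ to an object of $\HI$ which vanishes on $\bar H$ is zero.
\end{enumerate}

\textbf{Step 2:} Let $j\ge1$, $E=G_{-j}$ and $E'=\bar H_{-j}$. We claim that a map of sheaves $c:G\to E$ with $c(\bar H)\subset E'$ lands in $E'$. Let $Z$ be the centre of $E$. By Lemma \ref{basic}, $Z$ and $E/Z$ lie in $\HI$, as do the kernel and the image of $E'\to E/Z$. So $E/E'Z$ and $E'Z/E'=Z/(Z\cap E')$ lie in $\HI$. Apply ($*$) to these two sheaves in turn.

\textbf{Step 3:} For a generator $b$ of $H$, apply Step 2 to $c(g)=g^{-1}bg$. It shows that $b$ fixes every section of the $\A^1$-invariant sheaf $G/\bar H$. By Lemma \ref{gen}(1), so does $H$. Thus $\bar H$ is normal.

For a generator $a$ of $G$, we can now apply Step 2 to $c(g)=[g,a]$. It shows that $a$ is central in $G/\bar H$. By Lemma \ref{gen}(2), $G/\bar H$ lies in $\HI$. It is trivial by ($*$).
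\end{proof}

\subsection{Recognising a wedge}
Let $\mathcal C$ be the smallest class of pointed spaces that contains the point, $\PP^1$ and $\A^2\setminus\{0\}$, and is closed under equivalences, pushouts and retracts. Its members are $\A^1$-connected.

\begin{proposition}\label{recognition}
Suppose that $\cY\in\mathcal C$ has reduced motive $\Z(1)[2]^a\oplus\Z(2)[3]^c$. Then $\cY\simeq\cW$, where $\cW=(\PP^1)^{\vee a}\vee(\A^2\setminus\{0\})^{\vee c}$.
\end{proposition}
\begin{proof}
All spaces are taken $\A^1$-local, and spectra are $\A^1$-local $S^1$-spectra.

\textbf{Step 1:} The group $G=\pi_1^{\A^1}(\cY)$ is finitely generated. This property clearly passes to retracts. The fundamental group of a pushout of connected spaces is the pushout in strongly invariant groups. The image in it of the free group on the two sets of generators is strongly invariant by Lemma \ref{basic}(2), hence is everything.

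\textbf{Step 2:} There is a map $f:\cW\to\cY$ inducing an isomorphism of motives. Let $M\mapsto M^{tr}$ be the right exact functor from $\HI$ to homotopy invariant sheaves with transfers that is left adjoint to forgetting transfers. It sends $K_j$ to its quotient $\mathbf K_j^M$. By the Hurewicz theorem,
$$(G^{ab})^{tr}=(\mathbf K_1^M)^a\oplus(\mathbf K_2^M)^c=:L.$$
Since $G^{ab}$ is a quotient of $P$, the map $G\to L$ is an epimorphism. So the fibre of $\cY\to BL$ is connected. By (M3), the standard map $\cW\to BL$ lifts to a map $f:\cW\to\cY$. The induced map of motives is a matrix over $K_*^M(\C)$. It is determined by its effect on $L$, so it is the identity.

\textbf{Step 3:} We record a finiteness property. Let $R$ be a connective ring spectrum. Call an $R$-module \emph{finite} if it lies in the thick subcategory generated by $R\wedge\Gm^{\wedge j}$, $j=1,2$. A finite module $Q$ is bounded below. If $\pi_nQ$ is its lowest homotopy sheaf, there is a presentation
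$$\pi_0R\otimes P_1\to\pi_0R\otimes P_0\to\pi_nQ\to0,$$
with $P_0,P_1$ finite sums of copies of $K_1$ and $K_2$.

Indeed, module maps $\Sigma^iR\wedge\Gm^{\wedge j}\to Q$ are classified by $(\pi_iQ)_{-j}(\C)$. Attaching such cells in dimensions $i=n,n+1,\dots$ gives a map $Q'\to Q$ which is an isomorphism on all these groups, hence an equivalence. By compactness $Q$ is a retract of a finite subcomplex of $Q'$, and the presentation follows.

\textbf{Step 4:} The map $\Sigma^\infty f$ is an equivalence (compare \cite{ba}). Its cone is a finite module over the sphere spectrum $\mathbb S$. Suppose that the cone is non-zero, and let $M=\operatorname{coker}(d:P_1\to P_0)$ be its lowest homotopy sheaf. Its motive vanishes, so $M^{tr}=0$, and $P_1\to P_0^{tr}$ is an epimorphism. By projectivity there is $\psi:P_0\to P_1$ such that $1-d\psi$ becomes zero in $P_0^{tr}$. All non-zero entries of $1-d\psi$ then have negative degree, so it is nilpotent. Hence $d$ is an epimorphism, a contradiction.

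\textbf{Step 5:} The fibre $\Phi$ of $f$ satisfies $\Sigma^\infty\Phi=0$. Let $R=\Sigma^\infty_+\Omega\cY$, so that $\pi_0R=\Z[G]$. For a pointed map $\cZ\to\cY$ with fibre $\widetilde\cZ$, let $E(\cZ)$ be the cone of the map of $R$-modules $R\to\Sigma^\infty_+\widetilde\cZ$. Then $\mathbb S\wedge_RE(\cZ)=\Sigma^\infty\cZ$.

By universality of colimits, $E$ preserves pushouts. If $\cZ\to\cY$ is null, then $E(\cZ)=R\wedge\cZ$. Writing a suspension as a pushout of two points, we get $E(\Sigma\Gm^{\wedge j})=\Sigma R\wedge\Gm^{\wedge j}$ for every map $\Sigma\Gm^{\wedge j}\to\cY$. So $E(\cZ)$ is finite whenever $\cZ\in\mathcal C$.

The cone $Q$ of $E(\cW)\to E(\cY)$ is therefore finite, and $\mathbb S\wedge_RQ=0$ by Step 4. If $Q\ne0$, its lowest homotopy sheaf satisfies $M=IM$, contrary to Step 3 and Lemma \ref{nakayama}. Since $Q=\Sigma\Sigma^\infty\Phi$, the claim follows.

\textbf{Step 6:} By Step 4 and Proposition \ref{onto}, $\FF\to G$ is an epimorphism. So $\Phi$ is connected, and $\pi_1^{\A^1}\Phi$ is perfect by Step 5. Its quotient $N=\ker(\FF\to G)$ is perfect too.

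For $j\ge2$, conjugation makes $\FF_{-j}$ a $\Z[\FF]$-module, by Lemma \ref{basic}(4). By Proposition \ref{ring}, $N$ acts trivially on it. In particular $N$ centralises all commutators $[a_i(s),a_l(t)]$. So the generators commute in the image of $\FF$ in the $\A^1$-invariant sheaf $\mathrm{Aut}(N)$. By Lemma \ref{gen}(2) this image is abelian, and hence so is $N/Z(N)$. By Lemma \ref{basic} and perfectness, first $N=Z(N)$ and then $N=1$.

Now $\pi_1^{\A^1}\Phi$ is a quotient of $\pi_2^{\A^1}\cY$. It is abelian and perfect, so it is trivial. Step 5 and the Hurewicz theorem show that $\Phi$ is contractible.
\end{proof}

\section{$\A^1$-homotopy type of $\A^1$-connected surfaces}
In this section we check the hypotheses of Proposition \ref{recognition} for surfaces.

\begin{theorem}\label{connected}
Let $X$ be a non-proper $\A^1$-connected smooth complex surface, with Betti numbers $b_i$. Then
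$$X\simeq(\PP^1)^{\vee b_2}\vee(\A^2\setminus\{0\})^{\vee b_3}.$$
\end{theorem}
\begin{proof}
Write $X=\overline X\setminus D$, with $\overline X$ smooth projective and $D\ne\emptyset$ a simple normal crossing divisor.

\textbf{Step 1:} We describe $\overline X$ and $D$. The generic point agrees with a constant point in $\pi_0^{\A^1}(\overline X)(\C(X))$. By \cite[Theorem 2.4.3]{am} the two are joined by a chain of rational curves. So $\overline X$ is rationally connected, hence rational. After blowing up a point of $D$, there is a $\PP^1$-fibration $\overline X\to\PP^1$ with a section $\sigma$.

The generic fibre $V$ of $X\setminus\sigma$ is open in $\A^1_F$, where $F=\C(\PP^1)$. Let $G=\pi_1^{\A^1}(X)$. A $G$-torsor on $V$ is generically trivial, so it extends to $\A^1_F$, where it is trivial by strong invariance. As $V$ has Nisnevich homotopy dimension one, $V\to X$ is null in the $\A^1$-homotopy category. Spreading out, the inclusion of $U=X\setminus Z$ in $X$ is null, where $Z$ is the trace on $X$ of $\sigma$ and finitely many fibres.

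Since $\pi_1U(\C)\to\pi_1X(\C)$ is onto, $X(\C)$ is simply connected. Logarithmic $2$-forms on $(\overline X,D)$ inject into $H^2(U(\C),\C)$ \cite{de}, and this injection factors through the zero map from $H^2(X(\C),\C)$. So $H^0(K_{\overline X}+D)=0$. As $H^1(K_{\overline X})=0$, adjunction gives $H^1(D,\mathcal O_D)=0$. Thus $D$ is a disjoint union of trees of projective lines.

\textbf{Step 2:} We compute the motive. Suppose that $D$ has $n$ irreducible components and $c$ connected components, and let $\rho$ be the Picard rank of $\overline X$. Then
$$M(\overline X)=\Z\oplus\Z(1)[2]^\rho\oplus\Z(2)[4],\qquad M(D)=\Z^c\oplus\Z(1)[2]^n.$$
Localisation and duality \cite{vo1} give a triangle
$$M(X)\to M(\overline X)\to\Z(1)[2]^n\oplus\Z(2)[4]^c.$$
There are no non-zero maps $\Z(i)[2i]\to\Z(j)[2j]$ for $i\ne j$. So the second arrow consists of the diagonal $\Z\to\Z^c$ and a map $\Z^\rho\to\Z^n$. By realisation, the cokernel of the latter is $H_1(X(\C),\Z)=0$. Hence
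$$M(X)=\Z\oplus\Z(1)[2]^{b_2}\oplus\Z(2)[3]^{b_3},\qquad b_2=\rho-n,\quad b_3=c-1.$$

\textbf{Step 3:} It remains to show that $X\in\mathcal C$. Since $U\to X$ is null, $X$ is a retract of $X/U$. For $X'\subset X$ open, put $Q(X')=X'/(X'\setminus Z)$. The functor $Q$ takes unions of two open sets to pushouts. The curve $Z$ has simple normal crossings and its components are open subsets of $\PP^1$. So it suffices to show that $Q(X')\in\mathcal C$ in the following two cases.

\textbf{Case 1:} $X'$ contains no node of $Z$. By homotopy purity, $Q(X')$ is the Thom space of a line bundle on $Z\cap X'$. Cover this curve by open subsets $F$ of $\A^1$, over which the bundle is trivial. By \eqref{join}, each piece
$$\PP^1\wedge F_+\simeq\PP^1\vee(\Gm\wedge\Sigma F)$$
lies in $\mathcal C$.

\textbf{Case 2:} $X'$ is a suitable neighbourhood of a node $p$. Near $p$, embed $Z$ as an open subset of the union of the axes of $\A^2$. Extend the embedding to a morphism $X'\to\A^2$, which is \'etale at $p$. Shrink $X'$ so that the morphism is \'etale and $Z\cap X'$ is the whole preimage of the axes. Let $S$ be the finite set of points of the axes that are missed. Nisnevich excision gives
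$$Q(X')\simeq(\A^2\setminus S)/(\Gm\times\Gm).$$
An automorphism of $\A^2$ moves $S$ into a line, so by \eqref{join} the space $\A^2\setminus S$ is a wedge of copies of $\A^2\setminus\{0\}$. By (M3), any map from $\Gm\times\Gm$ to an $\A^1$-connected space is null. Therefore
$$Q(X')\simeq(\A^2\setminus S)\vee\Sigma(\Gm\times\Gm)\simeq(\A^2\setminus S)\vee\PP^1\vee\PP^1\vee(\A^2\setminus\{0\}).$$

Thus $X\in\mathcal C$, and Proposition \ref{recognition} applies.
\end{proof}

\begin{corollary}
Two $\A^1$-connected smooth complex surfaces are $\A^1$-weakly equivalent if and only if their spaces of complex points are homotopy equivalent. A smooth surface has the $\A^1$-homotopy type of $S^{2,1}$, respectively $S^{3,2}$, if and only if it is $\A^1$-connected and has the Betti numbers of $S^2$, respectively $S^3$.
\end{corollary}
\begin{proof}
Necessity follows from complex realisation. Properness is detected by $b_4$, and Theorem \ref{connected} covers the non-proper surfaces. A proper $\A^1$-connected surface is rational. By \cite[Theorem 3.2.1]{am}, its $\A^1$-homotopy type is that of $\PP^1\times\PP^1$ or of a fixed blow-up of $\PP^2$ in $b_2-1$ points. The rank and parity of the intersection form distinguish these.
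\end{proof}

\begin{example}
Let $p,q,r>1$ be pairwise coprime. The smooth locus of the weighted projective plane $\PP(p,q,r)$ is the quotient of the complement of the axes in $\A^3$ by a free action of $\Gm$, so it is $\A^1$-connected. It has $b_2=1$ and $b_3=2$. Whatever the weights, it is therefore $\A^1$-weakly equivalent to $\PP^1\vee(\A^2\setminus\{0\})^{\vee2}$, and so to the complex sphere $\{x^2+y^2+z^2=1\}$ with two points removed.
\end{example}

\end{document}
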